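# THE THURSTON BOUNDARY OF HIGHER TEICHMÜLLER SPACES OF CLOSED SURFACES

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Tame maps and tropical points. 3. Cutting a marked surface along a loop. 4. Closed surfaces. 5. Laminations and their lengths.

**Abstract.** Let $G$ be a split semisimple group with trivial center and $S$ a closed oriented surface of genus at least two. Fock and Goncharov proved that positive representations $\pi_1(S)\to G(\mathbb R)$ are faithful and discrete, and that their moduli space is an open cell. We show that this cell is the interior of a canonical closed ball on which the mapping class group acts. The boundary is the projectivisation of a space of laminations, which is piecewise linearly isomorphic to $\mathbb R^{-\chi(S)\dim G}$. If $G$ has rank at least two, faithfulness and discreteness persist, with uniform bounds, on an open subset of the boundary of full measure.

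## 1. Introduction

**Summary.** When a surface has holes, the positive atlas of Fock and Goncharov [FG] shows that its higher Teichmüller space is a cell. It also gives the cell a piecewise linear structure at infinity, and hence a Thurston boundary. For closed surfaces, [FG] determines only the diffeomorphism type. We construct the structure at infinity for all closed surfaces and all split groups. We then show that in rank at least two, almost every boundary point comes from a faithful and discrete action on a building. For $PGL_2$ no boundary point does.

**1. Positive representations.** Throughout, $G$ is a split semisimple group over $\mathbb Q$ with trivial center, of rank $r$. Let $H$ be its Cartan group, $W$ its Weyl group, and $\alpha_1,\dots,\alpha_r$ the simple roots. Put $\mathfrak a=\log H(\mathbb R_{>0})$, with closed positive chamber $\mathfrak a^+$. The Jordan projection of $g\in G(\mathbb R)$ is denoted $\lambda(g)\in\mathfrak a^+$.

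Let $S$ be a closed oriented surface with $\chi(S)<0$. Let $\Gamma_S$ be its mapping class group, and put $N=-\chi(S)\dim G$. Let $\mathcal L^+=\mathcal L^+_{G,S}$ be the moduli space of positive representations.

By [FG, Theorems 1.13 and 1.15], positive representations are faithful, discrete and positive hyperbolic. The space $\mathcal L^+$ is diffeomorphic to $\mathbb R^N$ and equals the Hitchin component.

**2. The closed ball.** A *cone complex* is a finite union of polyhedral cones glued along faces. A map of cone complexes is *PL* if it is continuous and is linear on each cone of some finite subdivision. Such maps are homogeneous and Lipschitz.

**Theorem 1.1.** *There exist*

- *a homeomorphism $\Psi:\mathcal L^+\to\mathbb R^N$,*
- *an action of $\Gamma_S$ on $\mathbb R^N$ by volume preserving PL homeomorphisms,*
- *PL maps $\lambda_\gamma:\mathbb R^N\to\mathfrak a^+$, for $\gamma\in\pi_1(S)$, with no common zero other than $0$,*

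*such that for every $\varphi\in\Gamma_S$ and every $\gamma\in\pi_1(S)$,*
$$\sup_{\rho\in\mathcal L^+}|\Psi(\varphi\rho)-\varphi\Psi(\rho)|<\infty,\qquad \sup_{\rho\in\mathcal L^+}|\lambda(\rho(\gamma))-\lambda_\gamma(\Psi(\rho))|<\infty .$$
*The choices made in the construction change $\Psi$ only by a PL homeomorphism and a bounded error.*

We call the points of this $\mathbb R^N$ *laminations*. Adding the sphere of rays of $\mathbb R^N$ gives the following.

**Corollary 1.1.** *The space $\mathcal L^+$ is the interior of a canonical closed ball $\overline{\mathcal L^+}$, on which $\Gamma_S$ acts by homeomorphisms. The identity of $\mathcal L^+$ extends to a continuous equivariant map from $\overline{\mathcal L^+}$ onto Parreau's compactification [P] by projectivised marked Jordan projections.*

**3. Faithfulness and discreteness at infinity.** Let $\ell:\mathfrak a\to\mathbb R$ be the sum of the positive roots. Let $|\gamma|$ be the length of $\gamma$ in a fixed hyperbolic metric on $S$. Set
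$$\mathcal O=\Big\{x\in\mathbb R^N:\ \inf_{\gamma\ne1}\ell(\lambda_\gamma(x))/|\gamma|>0\Big\}.$$
By [P], the vectors $\lambda_\gamma(x)$ are the translation vectors of an action of $\pi_1(S)$ on a Euclidean building. For $x\in\mathcal O$ this action is free and has discrete orbits. For $G=PGL_2$ the set $\mathcal O$ is empty.

**Theorem 1.2.** *Let $r\ge2$.*

*a) The cone $\mathcal O$ is open and dense, and its complement has measure zero.*

*b) Every point of the projectivisation $\mathbb P\mathcal O$ has a neighborhood in $\overline{\mathcal L^+}$ in which, for some $\kappa>0$, all representations satisfy*
$$\ell(\lambda(\rho(\gamma)))\ge\kappa\,|\Psi(\rho)|\,|\gamma|\qquad\text{for all }\gamma .$$

*c) The group $\Gamma_S$ acts properly discontinuously on $\mathcal L^+\cup\mathbb P\mathcal O$.*

**4. Comparison with the length spectrum.** Thurston's boundary can be defined by lengths alone. Ours in general cannot.

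**Proposition 1.1.** *If $-1\notin W$, for example if $G=PGL_m$ with $m\ge3$, then the map in Corollary 1.1 is not injective.*

We do not know whether Parreau's compactification is itself a ball. We also do not claim that the character variety of a closed surface has a positive atlas.

**5. Earlier work.** Laminations on closed surfaces are defined in [FG, §6.9] as a projective limit, whose topology is not determined there for general $G$. We do not use that definition. Le [Le] described laminations in type $A$ through affine buildings, and treated closed surfaces by cutting and gluing.

Equivariant compactifications were constructed by Alessandrini [A], Parreau [P], and Burger, Iozzi, Parreau and Pozzetti [BIPP2]. A closed ball compactification for $PSL_2\times PSL_2$ is given in [MOT]. To our knowledge, Corollary 1.1 was not known for general $G$. In [BIPP1] the boundary points of positive systole are shown to form an open domain of discontinuity, which is non-empty for $PSL_m$ with $m\ge3$. Theorem 1.2 shows that on our sphere they have full measure.

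Two ingredients of the proof have precedents. The tropicalisation of volume preserving maps by valuations comes from [GHK]. The Weyl group cover of a character variety, with its logarithmic volume form, is used in [T] to study the boundary complex of the complex variety. The main work here is to attach the resulting tropical space to the positive representations.

**6. The scheme of the proof.** Cutting along a loop gives length and twist parameters $(\lambda,\tau)$. If some $\alpha_i(\lambda)$ tends to $0$, the lengths of transverse curves blow up. We therefore use $z_i=\log(e^{\alpha_i(\lambda)}-1)$ as a coordinate. This produces a boundary which is too large and depends on the loop.

We show that the excess is collapsed by a PL map with contractible fibers onto
$$Q=(\mathfrak a\times\mathfrak a)/W .$$
The key estimate, Lemma 3.2, shows that the collapse does not change the coordinates of the cut surface.

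**Example.** For $PGL_2$, the collapse sends $(z,\tau)$ to $[z,\tau]$ if $z\ge0$, and to $[0,|\tau|-2z]$ if $z\le0$. Thus pinching a loop and twisting along it lead to the same lamination.

## 2. Tame maps and tropical points

**1. Tame maps.**

**Definition 2.1.** Let $\Theta$ be a map from a set onto a cone complex. A map $f$ from the same set to another cone complex is *$\Theta$-tame* if $f=f^t\circ\Theta+O(1)$ for some PL map $f^t$.

The map $f^t$ is unique, by homogeneity. Call two surjective maps *equivalent* if each is tame with respect to the other. They then differ by a unique PL homeomorphism and a bounded error.

When $\Theta$ is a coordinate system we simply say *tame*. A subtraction-free map is tame in logarithmic coordinates, and $f^t$ is its tropicalisation.

**Lemma 2.1.** *Let $f$ be a tame homeomorphism of $\mathbb R^M$. Then $f^t$ is proper and surjective, and its fibers are contractible.*

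**Proof.** If $f^t(x)=0$ with $x\neq0$, then $f$ is bounded on a ray, which is impossible. So $f^t$ is proper. It is the uniform limit of the homeomorphisms $f_k(x)=f(kx)/k$, hence it is onto.

The fiber $K$ over a point $p$ is a compact polyhedron, so it is a retract of some neighborhood $V$. Take a small ball $D$ centered at $p$. For large $k$ we have $K\subset f_k^{-1}(D)\subset V$. Thus $K$ is a retract of a ball. ∎

**2. Maps preserving the volume form.** On a split torus with coordinates $X_1,\dots,X_M$, put $\Omega=\bigwedge d\log X_j$. For $x\in\mathbb R^M$, define $\deg_x$ of a Laurent polynomial to be the maximum of $\langle m,x\rangle$ over its monomials $X^m$. Then $-\deg_x$ extends to a valuation of the function field.

For a dominant rational map $\pi$ of tori, set $\pi^t(x)=(\deg_x\pi^*X_j)_j$.

**Lemma 2.2.** *Let $\pi$ be a rational map of $M$-dimensional tori with $\pi^*\Omega=\kappa\Omega$ for a constant $\kappa\ne0$.*

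*a) The PL map $\pi^t$ has constant Jacobian $\kappa$, and $\deg_x\circ\,\pi^*=\deg_{\pi^t(x)}$.*

*b) Suppose the extension of function fields is Galois with group $W$. Then $W$ acts on $\mathbb R^M$ by PL maps, and $\pi^t$ is onto, with fibers the $W$-orbits.*

**Proof.** a) Let $x$ have $\mathbb Q$-independent coordinates. Write $\pi^*X_j=a_jX^{m_j}(1+\epsilon_j)$ with $\deg_x\epsilon_j<0$. The derivations $X_i\partial_i$ do not increase $\deg_x$. So the constant $\kappa-\det(m_j)$ has negative degree, and hence is zero.

It follows that distinct monomials in the $\pi^*X_j$ have distinct degrees. This gives the formula for such $x$. Both of its sides are continuous in $x$.

b) The elements of $W$ preserve $\Omega$, so a) applies to them. A Galois group acts transitively on the extensions of a valuation. Hence the non-empty fibers of $\pi^t$ are the orbits, and in particular $\pi^t$ is proper. Its Jacobian has constant sign, so its degree is non-zero and it is onto. ∎

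**3. Positive coordinates.** Fix a pinning $(B^\pm,x_i,y_i)$, and let $U\subset B^+$ be the unipotent radical. We write $gB$ for the flag $gBg^{-1}$.

The set $U_{>0}$ consists of the products $x_{i_1}(a_1)\cdots x_{i_m}(a_m)$ with all $a_j>0$, taken along a reduced word for $w_0$. The $a_j$ are the *Lusztig coordinates*. Let $f_i(u)$ be the sum of those $a_j$ with $i_j=i$. We use the same notation in $U^-$. Let $\Delta_i$ be the matrix coefficient from the lowest to the highest weight vector of the fundamental representation of weight $\omega_i$.

Let $\Sigma$ be a surface with punctures or marked boundary points. We call the lifts of these points to the universal cover *vertices*. Let $\mathcal X_\Sigma$ be the moduli space of framed local systems on $\Sigma$, and $\mathcal X^t_\Sigma$ its set of real tropical points. Its positive part $\mathcal X_\Sigma^+$ consists of the equivariant positive configurations of flags indexed by the vertices.

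We use the following facts. For (F1)–(F3), see [FG, §§5–7] and [GS].

**(F1)** An ideal triangulation identifies $\mathcal X_\Sigma$ birationally with a torus, and $\mathcal X^+_\Sigma$ with the positive part of this torus. Each triangle carries the Lusztig coordinates of $U/H$. Each internal edge carries a gluing parameter in $H$. The different normalisations of a gluing parameter differ by subtraction-free functions of the adjacent triangles.

**(F2)** The transition maps are subtraction-free and preserve $\pm\Omega$. The coordinates of the configuration at any finite set of vertices are subtraction-free functions on $\mathcal X_\Sigma$. For a configuration $(B^+,B^-,m_1B^-,\dots,m_1\cdots m_pB^-)$, one may use the Lusztig coordinates of $(m_1,\dots,m_p)$ modulo $H$.

**(F3)** In the normalisation of [GS], the $H$-valued monodromies at the punctures are monomials.

**(F4)** A generalized minor of any product $x_{i_1}(a_1)\cdots x_{i_k}(a_k)$ is a polynomial in the $a_j$ with non-negative coefficients [BZ]. Its degree is at most a constant $D=D(G)$. The Lusztig coordinates are subtraction-free expressions in generalized minors [FG, §5.2]. In Lusztig coordinates, $\Omega=du/\prod_i\Delta_i(u)$ for an invariant volume form $du$ on $U$; see [R].

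For a punctured surface, the logarithms of the monodromies in (F3) form a *surjective* linear map. Indeed, $H^1(\Sigma,\mathfrak g)\to H^1(\partial\Sigma,\mathfrak g)$ is onto at any local system with finite centralizer, so the monomial map is dominant.

By (F4), each generalized minor $\Delta$ has an expansion
$$\Delta(u_1\cdots u_p)=\sum_{k\le D}\ \sum_{j_1<\dots<j_k}P_k(u_{j_1},\dots,u_{j_k}),\qquad u_j\in U_{>0}.\tag{2.1}$$
Here $P_k$ is a polynomial with non-negative coefficients in the Lusztig coordinates, and it does not depend on $p$. Each of its monomials involves all $k$ arguments.

## 3. Cutting a marked surface along a loop

**1. Cut coordinates.** Let $d$ be an oriented simple loop on a marked surface $\Sigma$. Suppose given a triangulation in which $d$ meets exactly two triangles. We require these to form an annulus $A$ with one vertex on each boundary circle, whose two boundary edges are not glued to each other.

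We need two cases, and in both such a triangulation exists:

- $\Sigma$ is an annulus with marked points on both sides. Any pair of them, one on each side, can serve as the vertices of $A$.
- Two distinct punctures can be joined to the two sides of $d$ by disjoint arcs.

Take a point of $\mathcal X^+_\Sigma$ and a lift of $d$, with monodromy $g$. Let $B_1,B_2$ be the flags at the ends of an edge crossing this lift. The element $g$ is conjugate to a totally positive one. Adding its attracting and repelling flags $d^\pm$ keeps the configuration positive ([L, Theorems 5.6 and 8.9], [FG, §7.5]). We may therefore assume that
$$d^\pm=B^\pm,\qquad g=t=e^\lambda,\qquad B_1=u_1B^-,\qquad B_2=\varepsilon u_2B^- .$$
Here $\lambda$ is regular dominant, $u_j\in U_{>0}$, and $\varepsilon\in H$ is the element on which all simple roots equal $-1$.

Write $n^{(k)}=t^knt^{-k}$. Positivity of the orbit of $B_j$ means that $n_j:=u_j^{-1}u_j^{(1)}$ lies in $U_{>0}$. Conversely, $n_j$ determines $u_j$ by the convergent product
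$$u_j=\cdots n_j^{(-2)}n_j^{(-1)}.\tag{3.1}$$
So $\mathcal X_A^+$ is the space of triples $(\lambda,n_1,n_2)$ modulo $H(\mathbb R_{>0})$. Define the *twist* $\tau\in\mathfrak a$ and the vector $z\in\mathbb R^r$ by
$$\alpha_i(\tau)=\log\frac{f_i(n_1)}{f_i(n_2)},\qquad z_i=\log\big(e^{\alpha_i(\lambda)}-1\big).$$

Cut $\Sigma$ along $d$, and frame both new punctures by $d^+$. Replace the triangles of $A$ by the two self-folded triangles $(B_j,gB_j,d^+)$. Let $\zeta=(y,\lambda)\in Y\times\mathfrak a$ be the logarithmic coordinates of the cut surface. Thus $y$ consists of two groups of coordinates:

- the coordinates $y_A\in Y_A$ of the classes of $n_1$ and $n_2$ in $U/H$;
- the coordinates outside the interior of $A$.

Those in the second group are coordinates of $\mathcal X_\Sigma$, except that the gluing parameters on $\partial A$ are multiplied by functions of $(t,n_1,n_2)$. We obtain a homeomorphism
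$$F:Y\times\mathbb R^r\times\mathfrak a\longrightarrow\mathcal X^+_\Sigma,\qquad (y,z,\tau)\longmapsto F(y,z,\tau).$$

**Lemma 3.1.** *The map $F$ is subtraction-free in $e^y,e^z,e^\tau$.*

**Proof.** It suffices to treat a finite set of vertices of the two cut components adjacent to the lift. Add $d^+$ to this set, and use the coordinates of (F2), normalised by $f_i(n_2)=1$.

The factors $m_l$ between flags on the same side are subtraction-free in $e^\zeta$ and $e^\tau$. Up to conjugating the $u_j$ by powers of $t$, the remaining factor is $(\varepsilon u_2\varepsilon)^{-1}u_1$. The map $u\mapsto(\varepsilon u\varepsilon)^{-1}$ merely reverses a Lusztig word. By (F4), it remains to treat the generalized minors of the product (3.1).

Expand such a minor by (2.1). Take a monomial of $P_k$ whose $H$-weights in the $k$ arguments are $\beta_1,\dots,\beta_k$. Summing over $j_1<\dots<j_k\le-1$ multiplies it by
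$$\prod_{l=1}^k\big(e^{(\beta_1+\dots+\beta_l)(\lambda)}-1\big)^{-1}.$$
Each $\beta_l$ is a non-empty sum of simple roots, and $e^{\alpha_i(\lambda)}=1+e^{z_i}$. So each denominator is a polynomial in $e^z$ with positive coefficients. ∎

**2. The key estimate.** The inverse of $F$ is not tame. The part of it that does not cross $d$ is.

**Lemma 3.2.** *The map $\zeta$ is tame on $\mathcal X_\Sigma^+$. In particular, so is $\lambda(g)$.*

**Proof.** Each coordinate of $\zeta$ that is not already a coordinate of $\mathcal X_\Sigma$ is a subtraction-free function of a configuration $(E,d^+)$. Here $E$ is a finite set of vertex flags running from $B_j$ to $g^2B_j$, with $j=1$ or $2$. Conjugation by $\varepsilon$ exchanges the two sides, so take $j=1$. Replacing $g$ by $g^2$, assume that $E$ runs from $B_1$ to $gB_1$.

We claim that the logarithmic coordinates of $(E,d^+)$ and of $(E,g^{D+1}B_1)$ differ by a bounded amount. The latter are tame by (F2), so the claim implies the lemma.

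Put $n=n_1$ and $v=n^{(1)}\cdots n^{(D)}$, and translate by $(u_1n)^{-1}$. Then $E$ consists of $B^-$ and the flags $(m_l\cdots m_p)^{-1}B^-$, where $m_1\cdots m_p=n$. Moreover $d^+=B^+$, and
$$g^{D+1}B_1=vB^-=v^-B^+\qquad\text{for some }v^-\in U^-_{>0}.$$

Let $\Delta_i'$ be the matrix coefficient from the lowest weight vector to the vector of weight $\omega_i-\alpha_i$. The last equality gives $f_i(v^-)=\Delta'_i(v)/\Delta_i(v)$. We have
$$f_i(n)\,\Delta_i'(v)\ \le\ \Delta_i(nv)\ \le\ 2^{D+1}\Delta_i(v).$$

For the first inequality, the left side is the part of $\Delta_i(nv)$ that is linear in the coordinates of $n$. The other terms are non-negative.

For the second, expand $\Delta_i(n^{(0)}\cdots n^{(D)})$ by (2.1). Each term uses $k\le D$ of the factors. The coordinates of $n^{(j)}$ increase with $j$, because $\lambda$ is dominant. So each term is at most the term which uses the last $k$ factors, and that one is a term of $\Delta_i(v)$.

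Hence $f_i(n)f_i(v^-)\le2^{D+1}$. Conjugate by $H(\mathbb R_{>0})$ so that all $f_i(n)=1$. Then the Lusztig coordinates of the $m_l$ and of $v^-$ are bounded above.

Now move $v^-$ to the left through $m_1\cdots m_p$. We use that $x_i$ commutes with $y_j$ for $i\ne j$, and that
$$x_i(a)\,y_i(b)=y_i\Big(\frac b{1+ab}\Big)\,\alpha_i^\vee(1+ab)\,x_i\Big(\frac a{1+ab}\Big).$$
We obtain $m_l\cdots m_p\,v^-\in B^-\,m_l'\cdots m_p'$ for all $l$. Each coordinate of $m_l'$ is the corresponding coordinate of $m_l$, multiplied by a fixed product of powers of factors $1+ab$. These factors are bounded above and below.

Finally, $(v^-)^{-1}$ carries $(E,g^{D+1}B_1)$ to the configuration formed by $B^-$, the flags $(m'_l\cdots m'_p)^{-1}B^-$, and $B^+$. This proves the claim. ∎

**3. The Weyl group cover.** Let $\pi:\widetilde{\mathcal X}_\Sigma\to\mathcal X_\Sigma$ be the cover obtained by choosing a flag fixed by $g$. It is generically Galois with group $W$. For regular $t$, the map $u\mapsto u^{-1}tut^{-1}$ is an automorphism of the variety $U$. So $(e^\zeta,e^\tau)$ are birational coordinates on $\widetilde{\mathcal X}_\Sigma$.

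**Lemma 3.3.** *The form $\pi^*\Omega$ is a non-zero constant multiple of $\Omega$.*

**Proof.** Outside the interior of $A$, the map $\pi$ only multiplies coordinates by functions of $(t,n_1,n_2)$. So we may take $\Sigma=A$. Then $\mathcal X_A$ is the space of triples $(g,B_1,B_2)$ modulo $G$. We ignore constant factors, and put $\omega=\sum\omega_i$.

Define a rational volume form on the flag variety by
$$\eta_g(xB^-)=x_*du\Big/\prod_i\Delta_i(x^{-1}gx).$$
It is well defined, since numerator and denominator transform under $B^-$ by the same character. Divide the invariant form $dg\wedge\eta_g(B_1)\wedge\eta_g(B_2)$ by the Haar form of $G$. We compute the quotient in two slices.

First take $(B_1,B_2)=(B^+,B^-)$ and $g=u^-hu^+$. Then $dg=h^{2\omega}\,du^-\,dh\,du^+$, and the two denominators contribute $h^{\omega}$ each. By (F4) we get $\Omega(u^-)\wedge dh\wedge\Omega(u^+)$ modulo $H$. By (F1) and (F2), this is the form $\Omega$ of $\mathcal X_A$.

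Next take $g=t\in H$, and put $\delta=t^{-\omega}\prod_{\alpha>0}(t^\alpha-1)$. Weyl's integration formula contributes $\delta^2\,dt$. On the other hand,
$$dn_j=t^{\omega}\delta\,du_j,\qquad \prod_i\Delta_i(u_j^{-1}tu_j)=t^{-\omega}\prod_i\Delta_i(n_j).$$
Hence $\eta_t(B_j)=\delta^{-1}\Omega(n_j)$, and the factors $\delta$ cancel. What remains is $dt\wedge\Omega(n_1)\wedge\Omega(n_2)$ modulo $H$. This is the form $\Omega$ of $\widetilde{\mathcal X}_A$. ∎

**4. The tropical cutting theorem.** For $q=[\lambda,\tau]\in Q$, let $\lambda(q)$ be the dominant conjugate of $\lambda$. For $z\in\mathbb R^r$, define $\lambda(z)\in\mathfrak a^+$ by $\alpha_i(\lambda(z))=\max(z_i,0)$.

**Theorem 3.1.** *There are a PL map $R:Y_A\times\mathbb R^r\times\mathfrak a\to Q$, independent of $\Sigma$, and a PL homeomorphism $\mathcal X^t_\Sigma\cong Y\times Q$ with constant Jacobian, under which*
$$F^t(y,z,\tau)=\big(y,\,R(y_A,z,\tau)\big).$$
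*Moreover:*

*a) One has $\lambda(R(y_A,z,\tau))=\lambda(z)$.*

*b) For $z\ge0$, one has $R(y_A,z,\tau)=[\lambda(z),\tau-\sigma(y_A,z)]$, where $\sigma$ is PL.*

*c) For fixed $y_A$, the map $R(y_A,\cdot,\cdot)$ is onto, with compact contractible fibers.*

**Proof.** By Lemmas 2.2 and 3.3, $W$ acts on the tropical points $(\zeta,\tau)$, and $\pi^t$ identifies the quotient with $\mathcal X_\Sigma^t$.

Changing $\tau$ means moving one side of $d$ by an element of the centralizer of $g$. The chosen flag identifies this centralizer with $H$, and changing the flag changes the identification by an element of $W$. So the action has the form
$$w(\zeta,\tau)=\big(w\cdot\z\!eta,\ w\tau+\phi_w(\zeta)\big).$$
It is linear on $\lambda$, and $\phi_w$ depends only on $(y_A,\lambda)$.

Let $(\zeta,\sigma(\zeta))$ be the barycenter of the points $w^{-1}(w\cdot\zeta,0)$, $w\in W$, in the fiber over $\zeta$. Then $W$ acts linearly on $\tau-\sigma(\zeta)$.

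Every orbit meets the region $\lambda\in\mathfrak a^+$, which we identify with $\{z\ge0\}$. On this region $\pi^t=F^t$. Indeed, at a generic point of it the function $e^{z_i}=t^{\alpha_i}-1$ has leading monomial $t^{\alpha_i}$, with positive coefficient. So no cancellation occurs in the expressions given by Lemma 3.1.

By Lemma 3.2, the pair $(y,\lambda(z))$ is a function of $F^t(y,z,\tau)$. Two points of the region lie in one orbit exactly when they differ by an element of the stabilizer $W_\lambda$. They then have the same image under $F^t$, and hence the same $\zeta$. Thus $W_\lambda$ fixes $\zeta$. Consequently the rule
$$\pi^t(y,\lambda,\tau)\longmapsto\big(y,[\lambda,\tau-\sigma(\zeta)]\big),\qquad\lambda\in\mathfrak a^+,$$
defines a PL homeomorphism $\mathcal X^t_\Sigma\to Y\times Q$. Its Jacobian is constant by Lemma 2.2.

Under this identification, the restriction map $\mathcal X^t_\Sigma\to\mathcal X^t_A$ is $(y,q)\mapsto(y_A,q)$. Define $R$ to be the $Q$-component of $F^t$ for $\Sigma=A$. This gives the formula for $F^t$, together with a) and b). Part c) is Lemma 2.1, applied to $A$. ∎

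## 4. Closed surfaces

**1. The chart of a cut system.** A *cut system* $\mathcal C$ consists of one or two disjoint oriented simple loops on $S$, with connected complement. For $\rho\in\mathcal L^+$ and $c\in\mathcal C$, frame both punctures of $S-\mathcal C$ that come from $c$ by the attracting flag of $\rho(c)$.

The logarithmic coordinates $\zeta$ of this framed local system lie in the linear subspace $Z$ on which the two monodromies coming from each $c$ agree. By (F3), we can split $Z=Y\times\mathfrak a^{\mathcal C}$ and write $\zeta=(y,(\lambda_c))$.

Fix a lift $\tilde c$ of $c$. Call a flag *admissible* for $\tilde c$ if it is the attracting flag of another lift of a loop of $\mathcal C$, and that lift bounds one of the two complementary components adjacent to $\tilde c$.

Choose one admissible flag on each side of $\tilde c$. Their orbits under the stabilizer of $\tilde c$ define a point of $\mathcal X^+_A$. Let $(y_c,z_c,\tau_c)$ be its cut coordinates. By (F2), $y_c$ is a tame function of $\zeta$.

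We use the gluing theorem [FG, Theorem 1.16 and §7.8]. It says that $\rho\mapsto\zeta$ is a principal $\mathfrak a^{\mathcal C}$-bundle over the part of $Z$ where all $\lambda_c$ are regular dominant. (Over this part, the Weyl group action preserves positivity, so the choice of framing is immaterial.) The twists trivialise the bundle. Hence
$$\Phi_{\mathcal C}=\big(y,(z_c,\tau_c)_c\big):\ \mathcal L^+\longrightarrow Y\times(\mathbb R^r\times\mathfrak a)^{\mathcal C}$$
is a homeomorphism.

Define a PL map to $Y\times Q^{\mathcal C}$ by
$$R_{\mathcal C}\big(y,(z_c,\tau_c)_c\big)=\big(y,(q_c)_c\big),\qquad q_c=R\big(y_c^t(y,\lambda(z)),\,z_c,\,\tau_c\big),$$
and put $\Theta_{\mathcal C}=R_{\mathcal C}\circ\Phi_{\mathcal C}$.

**Lemma 4.1.** *The map $R_{\mathcal C}$ is proper and onto, with contractible fibers.*

**Proof.** By Theorem 3.1a), a point $(y,(q_c))$ determines all the $\lambda(z_c)$, and hence all the $y_c^t$. Its fiber is therefore a product of fibers from Theorem 3.1c). A homogeneous map with compact fiber over $0$ is proper. ∎

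Notice that $\zeta$ is $\Theta_{\mathcal C}$-tame, and that
$$q_c=R(y_c,z_c,\tau_c)+O(1).\tag{4.1}$$

**Lemma 4.2.** *The logarithmic coordinates of any finite configuration of flags admissible for $\tilde c$ are $\Theta_{\mathcal C}$-tame.*

**Proof.** Add the two chosen flags, and take the orbits under the stabilizer of $\tilde c$. This gives a point of $\mathcal X^+_\Sigma$ for an annulus $\Sigma\supset A$. Its cut coordinate $y_\Sigma$ is a tame function of $\zeta$. By Theorem 3.1 and (4.1), its logarithmic coordinates, read in $\mathcal X_\Sigma^t\cong Y_\Sigma\times Q$, equal $(y_\Sigma,q_c)+O(1)$. Now apply (F2). ∎

**2. Independence of the choices.**

**Proposition 4.1.** *The maps $\Theta_{\mathcal C}$, for all cut systems and all auxiliary choices, are equivalent. The PL homeomorphisms relating them multiply Lebesgue measure by constants.*

**Proof.** *Fixed $\mathcal C$.* A change of coordinates on $S-\mathcal C$ is tame in both directions, by (F2).

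Suppose we choose other admissible flags, obtaining $q_c'$ in place of $q_c$. By (4.1) and Theorem 3.1, $q_c'$ is a tame function of the new point of $\mathcal X_A^+$. So it is $\Theta_{\mathcal C}$-tame, by Lemma 4.2. The situation is symmetric, which proves equivalence.

*From $\{c\}$ to $\{c,d\}$.* For $c$, use in both charts the same two flags. Choose them among the lifts of $c$, and admissible for the larger system. By (4.1), the two versions of $q_c$ then differ by a bounded amount.

For $d$, use an annulus $A\subset\Sigma=S-c$ whose vertices are the two punctures of $\Sigma$. By Theorem 3.1, the coordinates of $\mathcal X^+_\Sigma$ and the pair $(\zeta,q_d)$ are tame functions of each other. Here $\zeta$ denotes the coordinates of $S-c-d$. Hence $\Theta_{\{c\}}$ and $\Theta_{\{c,d\}}$ are equivalent.

Any two non-separating loops are joined by a chain in which consecutive loops form a cut system [Ha]. A change of orientation is covered by going to a neighbor and back. So all the charts are equivalent.

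*Measures.* By Theorem 3.1b), $R_{\mathcal C}$ maps the region $z>0$ injectively, with constant Jacobian, onto a set of full measure.

On this region, a change of the first kind is a tropicalised transition map in $\zeta$, followed by a translation of the twists that depends only on $\zeta$. A change of the second kind is given by $\pi^t$, and leaves $\tau_c$ fixed.

By (F2) and Lemmas 2.2 and 3.3, these maps have Jacobians of constant absolute value. Each of their linear pieces commutes with the surjective linear map given by the monodromies. So the Jacobians are unchanged on restriction to the subspace where the monodromies agree. ∎

**3. Eigenvalues.**

**Proposition 4.2.** *For every $\gamma\in\pi_1(S)$, the map $\rho\mapsto\lambda(\rho(\gamma))$ is $\Theta_{\{c\}}$-tame.*

**Proof.** This is clear if $\gamma$ is conjugate to a power of $c$. Otherwise, we construct a triangulated $\gamma$-periodic polygon, with vertices on both sides of the axis of $\gamma$, whose coordinates are $\Theta_{\{c\}}$-tame. Its quotient is an annulus with monodromy $\rho(\gamma)$, so Lemma 3.2 then applies.

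If the axis crosses no lift of $c$, take two orbits of vertices of the complementary component that contains it, one on each side. The coordinates are then tame functions of $\zeta$.

Now suppose the axis crosses the lifts $e_j$, $j\in\mathbb Z$, in this order. Let $D_j$ be the component between $e_j$ and $e_{j+1}$. Choose, $\gamma$-periodically, two vertices $a_j,a_j'$ of $D_j$ to the left of the axis and one vertex $b_j$ to the right. Take them to belong to lifts other than $e_j$ and $e_{j+1}$. Use the triangles
$$(a_j,a_j',b_j),\qquad(a'_j,a_{j+1},b_j),\qquad(a_{j+1},b_{j+1},b_j).$$
For any two adjacent triangles, the four flags at their vertices are admissible for a single lift $e_j$. So all the coordinates are tame, by Lemma 4.2. ∎

**4. Proof of Theorem 1.1.** Take $\mathcal C=\{c\}$. Theorem 3.1, applied to the annulus, shows that $Y_A\times Q$ is PL homeomorphic to a vector space, with constant Jacobian. We have
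$$\dim Y=N-2r\ \ge\ \dim G-3r=\dim Y_A .$$
So $Y\times Q$ is likewise identified with $\mathbb R^N$.

By Lemma 4.1, $R_{\{c\}}$ is a proper cell-like map between manifolds of dimension $N\ge6$. Siebenmann's theorem [Si] states that, in dimension at least five, such a map is a uniform limit of homeomorphisms. Choose a homeomorphism $h$ within distance one of $R_{\{c\}}$, and set $\Psi=h\circ\Phi_{\{c\}}$. Then $\Psi=\Theta_{\{c\}}+O(1)$.

A mapping class carries $\Theta_{\{c\}}$ to the chart of another cut system. By Proposition 4.1, it is therefore within bounded distance of a unique PL homeomorphism. By uniqueness, these homeomorphisms form an action.

The action multiplies the volume by a character $\Gamma_S\to\mathbb R_{>0}$. This character is trivial, because $\Gamma_S$ has finite abelianisation. Proposition 4.1 also gives the independence of the choices, and Proposition 4.2 provides the maps $\lambda_\gamma$.

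Finally, suppose that all the $\lambda_\gamma$ vanish at some $x\ne0$. Then every Jordan projection is bounded along the path $\Psi^{-1}(sx)$, $s\ge0$, which leaves every compact set. But marked Jordan projections define a proper map on the character variety [P], and $\mathcal L^+$ is closed in it. This is a contradiction. ∎

**Proof of Corollary 1.1.** A homeomorphism of $\mathbb R^N$ within bounded distance of a PL homeomorphism extends to the radial compactification. This gives the action, and shows that the ball is canonical.

Suppose that $\rho_k$ tends to the ray of a unit vector $x$. Then $\lambda(\rho_k(\gamma))/|\Psi(\rho_k)|\to\lambda_\gamma(x)$ for every $\gamma$, and these limits are not all zero. This gives the map to Parreau's compactification. Its image is compact and dense, so it is onto. ∎

## 5. Laminations and their lengths

**1. Geodesic currents.** We use three results.

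**(C1)** ([BGLPW], [MZ]) For every $\rho\in\mathcal L^+$ there is a geodesic current $\mu_\rho$ with $i(\mu_\rho,\gamma)=\ell(\lambda(\rho(\gamma)))$ for all $\gamma$.

**(C2)** ([BIPP1]) For a non-zero current $\mu$, put $m(\mu)=\inf_{\gamma\ne1} i(\mu,\gamma)/|\gamma|$. If $m(\mu)=0$, then one of the following holds:

- $i(\mu,d)=0$ for some essential simple loop $d$;
- $\mu$ is a *filling* measured lamination, that is, one which meets every such loop.

The group $\Gamma_S$ acts properly discontinuously on the set of projective currents with $m>0$.

**(C3)** ([LM], [Hm]) A locally finite $\Gamma_S$-invariant measure on the space of measured laminations, concentrated on the filling ones, is a multiple of Thurston's measure.

Suppose that the intersection numbers of a sequence of currents with every closed curve converge. Then the sequence converges. This follows from Bonahon's compactness theorem [Bo], together with Otal's theorem that these numbers determine a current [O].

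So Theorem 1.1 and (C1) give currents $\mu_x$, for $x\in\mathbb R^N$, with
$$i(\mu_x,\gamma)=\ell(\lambda_\gamma(x)).$$
The map $x\mapsto\mu_x$ is continuous, homogeneous, equivariant and proper. Moreover, $\rho\mapsto\mu_\rho/(1+|\Psi(\rho)|)$ extends continuously to $\overline{\mathcal L^+}$, with value $\mu_x$ at the ray of a unit vector $x$.

The function $m$ is continuous. Indeed, $m(\mu)$ is the minimum of $i(\mu,\cdot)$ over the compact set of currents of length one.

**2. Proof of Theorem 1.2.** The preceding remarks and (C2) give b), c) and the openness of $\mathcal O$. It remains to show that each of the two alternatives in (C2) holds only on a set of $x$ of measure zero.

*Simple loops.* There are countably many, so we fix one, $d$. If $d$ is non-separating, then $\lambda_d=\lambda(q_d)$ in the chart $\Theta_{\{d\}}$. This vanishes only on a null set.

If $d$ is separating, take a cut system $\mathcal C$ with one loop on each side of $d$. Apply Theorem 3.1 to the loop $d$ in $\Sigma=S-\mathcal C$. In the cut coordinates of $\Sigma$, let $M$ be the linear subspace on which the monodromies along $\mathcal C$ agree. Then $Z$ is the image of
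$$\big(M\cap\{\lambda_d\in\mathfrak a^+\}\big)\times\mathfrak a$$
under the finite-to-one PL map $\pi^t$. The subspace $M$ contains the coordinates of positive representations, for which $\lambda_d$ is regular dominant. So $\{\lambda_d=0\}$ has positive codimension in $Z$, and the corresponding set of laminations is null.

*Filling laminations.* Let $E$ be the set of those $x$ for which $\mu_x$ is a filling measured lamination. It is an invariant Borel cone. Push Lebesgue measure on $E$ forward by $x\mapsto\mu_x$, and call the result $\nu$.

The measure $\nu$ is locally finite, because the map is proper. It is invariant, by Theorem 1.1. By (C3) it is a multiple of Thurston's measure, which is homogeneous of degree $-3\chi(S)$.

On the other hand, $\nu$ is homogeneous of degree $N=-\chi(S)\dim G$. Since $r\ge2$, we have $\dim G>3$. Therefore $\nu=0$. ∎

**3. Proof of Proposition 1.1.** Take a separating loop $d$, and a cut system $\mathcal C$ with one loop on each side of it. Fix $\rho\in\mathcal L^+$ and a regular $\xi\in\mathfrak a^+$. Let $\rho_s$ be obtained from $\rho$ by the twist $s\xi$ along $d$.

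For the loops of $\mathcal C$, choose admissible flags that are not separated from the given lift by any lift of $d$. Then the $q_c$ stay bounded along the path $\rho_s$. By Theorem 3.1, the coordinates of $S-\mathcal C$ equal
$$s\,\big(0,[0,\xi]\big)+O(1).$$
So $\rho_s$ converges in $\overline{\mathcal L^+}$, and non-proportional $\xi$ give different limits.

Suppose that $\gamma$ crosses $d$ exactly $2k$ times. If $k=0$, then $\lambda(\rho_s(\gamma))$ is constant. Otherwise, $\rho_s(\gamma)$ is the product of $\rho(\gamma)$ with $2k$ conjugates of $e^{\pm s\xi}$, with alternating signs. Their attracting and repelling flags lie at the ends of distinct lifts of $d$, so they are pairwise transverse. Taking the leading term in each fundamental representation, we find
$$\lambda(\rho_s(\gamma))=sk\,(\xi-w_0\xi)+O(1).$$
The leading term is unchanged when $\xi$ is replaced by $-w_0\xi$. If $-1\notin W$, we can choose $\xi$ so that these two vectors are not proportional. ∎
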